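\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\ff}{\mathfrak f}
\newcommand{\cc}{\mathfrak c}
\newcommand{\hgt}{\operatorname{ht}}

\begin{document}

\title[Hybrid subconvexity for twists of $GL(3)$ $L$-functions]{Poincar\'e series and bounds for $L$-functions:\\ Hybrid subconvexity for twists of $GL(3)$ $L$-functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi$ be any Hecke-Maass cusp form for $SL(3,\mathbb Z)$, let $\chi$ be a primitive character to a prime modulus $M$, and put $T=1+|t|$. We prove unconditionally that
$$
L\left(\tfrac12+it,\pi\otimes\chi\right)\ll_{\pi,\varepsilon}(MT)^{\frac35+\varepsilon}+M^{\frac23+\varepsilon}T^{\frac13}.
$$
The same bound holds for the $L^4$-norm over an interval of length $\min\{T,(MT)^{1/5}\}$.
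\end{abstract}

\maketitle

\section{Introduction}

Fix a Hecke-Maass cusp form $\pi$ for $SL(3,\mathbb Z)$, with Fourier coefficients $\lambda(m,n)$ scaled so that $\lambda(1,1)=1$ (see \cite{G}). For a primitive character $\chi$ modulo $M$ consider
$$
L(s,\pi\otimes\chi)=\sum_{n=1}^\infty\lambda(1,n)\chi(n)n^{-s}.
$$
At $s=\frac12+it$ convexity gives the bound $(MT)^{3/4+\varepsilon}$, where $T=1+|t|$. For $M$ prime and $t=0$, Munshi \cite{Mu1} lowered the exponent by $1/1612$, assuming the Ramanujan and the Ramanujan-Selberg conjectures. He then removed these hypotheses and saved $1/308$ in \cite{Mu2}. Holowinsky and Nelson \cite{HN} saved $1/36$, and Sharma \cite{Sh} saved $1/32$. The last two results were made uniform in $t$ by Lin \cite{Li} (see \cite{Sc} for number fields) and by Huang and Xu \cite{HX}, whose hybrid bound is $(MT)^{23/32+\varepsilon}$. For $M=1$ Aggarwal, Leung and Munshi \cite{ALM} obtained $T^{5/8+\varepsilon}$. We improve all these estimates.

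\begin{theorem}\label{thm1}
Let $\pi$ be a Hecke-Maass cusp form for $SL(3,\mathbb Z)$, and let $\chi$ be a primitive character modulo $M$, where $M$ is a prime or $1$. For $t\in\mathbb R$ and $T=1+|t|$ we have
$$
L\left(\tfrac12+it,\pi\otimes\chi\right)\ll_{\pi,\varepsilon}(MT)^{\frac35+\varepsilon}+M^{\frac23+\varepsilon}T^{\frac13}.
$$
\end{theorem}

So the hybrid exponent is at most $2/3$ everywhere, and it is $3/5$ as soon as $T\geq M^{1/4}$. For $T\leq M^{1/4}$ the bound grows only like $T^{1/3}$, which is slower than the growth $T^{1/2}$ of a Weyl type bound. In particular the convexity bound $M^{3/4+\varepsilon}$ for the central value holds on the whole segment $|t|\leq M^{1/4}$. The proof bounds a short fourth moment at no extra cost.

\begin{theorem}\label{thm2}
Let $\pi$ and $\chi$ be as above, $T\geq1$ and $\Delta=\min\{T,(MT)^{1/5}\}$. Then
$$
\int_T^{T+\Delta}\left|L\left(\tfrac12+it,\pi\otimes\chi\right)\right|^4\mathrm dt\ll_{\pi,\varepsilon}(MT)^{\frac{12}5+\varepsilon}+M^{\frac83+\varepsilon}T^{\frac43}.
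$$
\end{theorem}

Strong bounds were already known for self-dual $\pi$, where one can use the non-negativity of central values. Blomer \cite{B} proved $M^{5/8+\varepsilon}$ for quadratic $\chi$, and Lin, Nunes and Qi \cite{LNQ} proved $T^{3/5+\varepsilon}$ for $M=1$. Ganguly, Humphries, Lin and Nunes \cite{GHLN} reached the hybrid exponent $3/5$ in suitable ranges. Theorem~\ref{thm1} gives this hybrid exponent without self-duality.

We use no circle method. The square of the twisted coefficient sum is written as the pairing of a vector in $\pi$ with a Poincar\'e series, and we estimate the norm of this series after amplification. Amplification is due to Duke, Friedlander and Iwaniec \cite{DFI}. Its use for periods goes back to Iwaniec and Sarnak \cite{IS}, and was developed in higher rank by Marshall \cite{Ma}, Nelson \cite{N}, Hu and Nelson \cite{HuN} and Yang \cite{Y}. Working with the square is suggested by \cite{Sh}, and we shorten the vector by unipotent averaging as in Venkatesh \cite{V}.

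Our gain has two sources. The first is an arbitrary factorization $t=Kr$. With an amplifier of length $L$, the Poincar\'e series is then locally a sum of about $r^4L^3$ pieces, which oscillate modulo $M$ and with frequency $K$. The second is that two such pieces in general position have correlation $O(1/MK)$. We prove this modulo $M$ in Section~\ref{char} and at infinity in Section~\ref{osc}. So the pieces behave as if they were orthogonal as long as $r^4L^3\leq MK$.

\begin{remark}
One would like the bound $(MT)^{3/5+\varepsilon}$ for all $t$. We do not obtain it for $T<M^{1/4}$. There the parameter $r\leq T$ is too small, and the amplifier is a less efficient substitute. To do better by this method one needs cancellation between the correlations of different pairs of pieces, which we add up in absolute value.
\end{remark}

\section{The set up}

Throughout, $Q$ denotes a large number of size $M(1+|t|)$. Fixed objects and implied constants may depend on $\pi$ and $\varepsilon$. We write $X\prec Y$ for $X\ll Q^{C\varepsilon}Y$ with $C$ absolute. A smooth function is \emph{mild} if it is supported in a fixed compact set and its derivatives of order $j$ are $\ll_jQ^{C(j+1)\varepsilon}$.

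\subsection{Approximate functional equation}
Let
$$
S(N,t)=\sum_n\lambda(1,n)\chi(n)n^{-it}V(n/N).
$$
We insert a smooth partition of unity in \cite[Theorem 5.3]{IK}, and move the integral defining the cut-off function to real part $\varepsilon$. This gives
\begin{equation}\label{afe}
L\left(\tfrac12+it,\pi\otimes\chi\right)\prec1+\sum_NN^{-1/2}\int_{|v|\leq Q^\varepsilon}|S(N,t+v)|\,\mathrm dv,
\end{equation}
with $O(\log Q)$ values of $N\leq Q^{3/2+\varepsilon}$. Here $V$ is a fixed real smooth function, supported as close to $1$ as we wish. The Hecke relations give $|S(N,t)|^2=\sum_{(d,M)=1}S^\star(N/d,t)$, where
$$
S^\star(N,t)=\sum_{m,n}\lambda(m,n)\bar\chi(m)\chi(n)(m/n)^{it}V(m/N)V(n/N).
$$
Together with the Rankin-Selberg bound they also give $S^\star(N,t)\prec N^2$.

After complex conjugation we may take $t>0$. Let $Q=Mt$, and choose parameters with
\begin{equation}\label{par}
t=Kr,\qquad r\geq Q^{\varepsilon/2},\qquad1\leq K\leq r^4,\qquad L_0\leq L\ll Q^{1/3},
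\end{equation}
where $L_0$ is a large constant. We will show for $N\leq Q^{8/5}$ that
\begin{equation}\label{goal}
\int_0^r|S^\star(N,t+\tau)|^2\mathrm d\tau\prec N^2\mathcal M,\qquad\mathcal M=\frac{(MK)^3}L+(MK)^2r^4L^2.
\end{equation}
For small ordinates $|t_0|\leq M^\varepsilon$ we will show that
\begin{equation}\label{goal0}
|S^\star(N,t_0)|^2\prec N^2\mathcal M,\qquad\text{with}\quad K=1,\quad t=r=M^{2\varepsilon}.
\end{equation}
Put $R=N/Q$. Since $\mathcal M\geq Q^2r^2L^2$, the trivial bound suffices when $R<2L$. So we may assume that $2L\leq R\leq Q/2L$.

\subsection{An automorphic vector}
Let $G=PGL(3,\mathbb R)$ and $\Gamma=SL(3,\mathbb Z)$. Let $A$ and $B$ be the diagonal and the lower triangular subgroups of $G$. We put
$$
n(x)=\begin{pmatrix}1&x_1&x_3\\&1&x_2\\&&1\end{pmatrix},\qquad a(y)=\begin{pmatrix}1/y&&\\&1&\\&&y\end{pmatrix},
$$
and $\mathbf y(y_1,y_2)=\operatorname{diag}(y_1y_2,y_2,1)$. Let $U$ be the group of the matrices $u(z)=n(0,0,z)$, and let $n_1=n(1,1,0)$.

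Consider pairs $(p,l)$ of a non-zero column and a non-zero row, each taken up to scaling, with the action $g(p,l)=(gp,lg^{-1})$. The pair is a \emph{flag} if $lp=0$, and an \emph{antiflag} otherwise. The base flag is $\ff_0=(e_3,e_1^t)$ and the base antiflag is $\cc_0=(e_2,e_2^t)$. The function
$$
\mathcal X(p,l)=-\frac{l_2p_3}{l_1p_2}
$$
on flags is $U$-invariant, and $\mathcal X(n(x)\ff_0)=x_1/x_2$. Let $\mathcal F$ be the set of flags over $\mathbb F=\mathbb F_M$, with the uniform probability measure, and put $v=\bar\chi(\mathcal X)\in L^2(\mathcal F)$. A character of a fraction is taken to be zero if the numerator or the denominator vanishes. If $M=1$, then $\mathcal F$ is a point and $v=1$.

Let $\varphi$ be a right translate of the Maass form by a fixed element of $A$, chosen so that its Whittaker function satisfies $W(1)\neq0$. For $m,n\geq1$ we have
\begin{equation}\label{four}
\int_{[0,1]^3}\varphi(n(x)g)e(-nx_1-mx_2)\,\mathrm dx=\frac{\lambda(m,n)}{mn}W(\mathbf y(n,m)g).
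\end{equation}
For $\gamma\in\Gamma$ we define
$$
\varphi_K(g)=\frac1K\int_0^K\varphi(ga(K)u(z))\,\mathrm dz,\qquad
\Phi(g,\gamma\ff_0)=\frac1M\sum_{j\bmod M}\varphi_K\left(u(j/M)a(M)\gamma^{-1}g\right).
$$
Inside the stabilizer of $\ff_0\bmod M$ in $\Gamma$, the condition $M^2|\gamma_{13}$ defines a subgroup with coset representatives $u(Mj)$, and $a(M)$ conjugates this subgroup into $\Gamma$. So $\Phi$ is a well defined bounded function on $\Gamma\backslash(G\times\mathcal F)$. It has the Hecke eigenvalues of $\pi$ at the primes other than $M$.

In a unitary representation of $G$ without invariant vectors, a spherical matrix coefficient is $\ll(s_1/s_3)^{-1/2+\varepsilon}$, where $s_1\geq s_2\geq s_3$ are the singular values \cite{Oh}. At $u(z)$ this is $(1+|z|)^{-1+2\varepsilon}$, so $\|\varphi_K\|^2\prec1/K$. For $M\nmid j$ the matrix $Mu(j/M)$ lies in $\Gamma\operatorname{diag}(1,M,M^2)\Gamma$. Averaging over this double coset multiplies $\varphi_K$ by
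$$
\frac{M^2|\lambda(1,M)|^2-(M^2+M+1)}{M(M+1)(M^2+M+1)}\prec\frac1M,
$$
by the Rankin-Selberg bound. Opening the square we get the following.

\begin{lemma}\label{norm}
We have $\|\Phi\|^2\prec(MK)^{-1}$.
\end{lemma}

\subsection{The Poincar\'e series}
The map $(u,y,b)\mapsto uyn_1b$ is a diffeomorphism from $U\times A\times B$ onto an open subset of $G$. We call $f$ \emph{admissible} (at scale $R$) if it is supported in this set and
\begin{equation}\label{adm}
f(g)=\int_0^r\varrho(\tau)\,|\mathcal X(g\ff_0)|^{i(t+\tau)}w_\tau(y,b)\,\mathrm d\tau\qquad\text{for}\quad g=u\,a(R)\,y\,n_1a(r)\,b.
\end{equation}
Here $\|\varrho\|_2\leq1$, and the $w_\tau$ are uniformly mild on $A\times B$. Set
$$
P(g,\ff)=\sum_{\gamma\in U(\mathbb Z)\backslash\Gamma}f(\gamma g)v(\gamma\ff),
$$
and let $(\Phi,P)$ be the integral of $\Phi P$ over $\Gamma\backslash(G\times\mathcal F)$.

We now choose $f$. Let $\kappa\geq0$ be a fixed bump function on $B$, supported close to the identity, with mass one for the right Haar measure. Put
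$$
W^\sharp(y_1,y_2)=\frac1K\int_0^K\int_BW\left(\mathbf y(y_1,y_2)a(K)^{-1}b\,a(K)u(z)\right)\kappa(b)\,\mathrm db\,\mathrm dz.
$$
If $\bar n\in B$ is unipotent and close to the identity, then so is $u(-z)a(K)^{-1}\bar na(K)u(z)$, uniformly for $0\leq z\leq K$. Since $W$ is left $U$-invariant, it follows that near $(1,1)$ the function $W^\sharp$ has bounded derivatives and is bounded away from zero. Let
$$
G_\tau(y_1,y_2)=\frac{y_1y_2V(y_1)V(y_2)}{W^\sharp(y_1,y_2)}\left(\frac{y_2}{y_1}\right)^{i(t+\tau)},\qquad f_\tau(a(Rr)n(x)b)=t\,\hat G_\tau(Kx_1,Kx_2)\kappa(b).
$$

Let $P_\tau$ be the series formed with $f_\tau$. We unfold it and write $\ff=n(j)\ff_0$ with $j\in\mathbb F^3$. The integral over $U(\mathbb Z)\backslash U$ leaves the Fourier coefficients \eqref{four}, and the measure on $U\backslash G$ is $(Rr)^2\mathrm dx_1\mathrm dx_2\mathrm db$. Since $MRrK=N$, the term $(m,n)$ contributes
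\begin{multline*}
\frac{M(Rr)^2}{|\mathcal F|}\frac{\lambda(m,n)}{mn}W^\sharp\left(\frac nN,\frac mN\right)\sum_{j_1,j_2}\bar\chi(j_1)\chi(j_2)e\left(-\frac{nj_1+mj_2}M\right)\\
\times t\int_{\mathbb R^2}\hat G_\tau(Kx)\,e\left(\frac{K(nx_1+mx_2)}N\right)\mathrm dx.
\end{multline*}
The last integral equals $K^{-2}G_\tau(n/N,m/N)$, so only $m,n\geq1$ occur. Evaluating the Gauss sums we obtain $(\Phi,P_\tau)=C_0S^\star(N,t+\tau)$, where $C_0$ is independent of $\tau$ and $|C_0|\asymp r(MK)^{-3}$.

By integration by parts we may truncate $f_\tau$ smoothly to $|x_1|,|x_2|\asymp r$, with a negligible error. After the substitution $y_i\mapsto y_i/|x_i|$, the variable $x$ occurs only in the amplitude of the integral for $|x_2/x_1|^{i(t+\tau)}\hat G_\tau(Kx)$. By the second derivative test, this function and all its derivatives in $\log|x_i|$ are $O(1/t)$. Finally, with $y=\mathbf y(x_1/r,x_2/r)$,
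$$
a(Rr)n(x)b\in U\,a(R)\,y\,n_1a(r)\,y^{-1}b.
$$
So $f=\int\varrho(\tau)f_\tau\,\mathrm d\tau$ is admissible after the truncation.

In the situation of \eqref{goal0} we make three changes. Let $n_0=n(r,r,0)$. We use $\varphi(gn_0^{-1})$ in place of $\varphi_K(g)$, which does not affect Lemma~\ref{norm}. We take $\kappa$ supported within $r^{-5}$ of the identity, and let $W^\sharp=\int W(\mathbf y\,n_0bn_0^{-1})\kappa(b)\,\mathrm db$. We put $f(a(Rr)n(x)n_0b)=t\hat G(x_1,x_2)\kappa(b)$, where $G$ is defined with $t_0$ in place of $t+\tau$. The computation above is unchanged, and we may now truncate to $|x_1|,|x_2|\leq r/2$. As $r\prec1$, the result is mild in the coordinates \eqref{adm}. It remains so after division by $|\mathcal X|^{i(t+\tau)}$. Hence it is admissible, with $\varrho$ the indicator function of $[0,1]$.

\begin{lemma}\label{period}
For every $\varrho$ with $\|\varrho\|_2\leq1$ there is an admissible $f$ such that
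$$
\int_0^r\varrho(\tau)S^\star(N,t+\tau)\,\mathrm d\tau\ll\frac{(MK)^3}r|(\Phi,P)|+Q^{-10}.
$$
In the situation of \eqref{goal0} the same holds with $S^\star(N,t_0)$ on the left.
\end{lemma}

\subsection{Amplification}
Let $\ell,\ell'$ run over the primes in $(L,2L]$ other than $M$, and let $\Gamma_\ell$ be the set of integral matrices of determinant $\ell$. Summing $P$ over $\Gamma\backslash\Gamma_\ell$ multiplies $(\Phi,P)$ by a number $\ell\,\overline{x_\ell}$ with $|x_\ell|=|\lambda(1,\ell)|$. The prime number theorem for $\pi\times\tilde\pi$ (see \cite{LWY}, and \cite{RS} for the prime powers) gives $\sum|x_\ell|^2\sim L/\log L$.

Let $H$ be the group of real $2\times2$ matrices of determinant $\pm1$, placed in the four corners of a $3\times3$ matrix with central entry $1$. Let $\Gamma_H=SL(2,\mathbb Z)\subset H$. We define
$$
\Psi(g,\ff)=\sum_{\gamma\in U(\mathbb Z)\backslash\Gamma_H}f(\gamma g)v(\gamma\ff),\qquad
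\mathcal P(g,\ff)=\sum_\ell\frac{x_\ell}\ell\sum_{\gamma\in\Gamma_H\backslash\Gamma_\ell}\Psi(\gamma g,\gamma\ff).
$$
Then $(\Phi,\mathcal P)=(\Phi,P)\sum|x_\ell|^2$, and Cauchy's inequality gives
\begin{equation}\label{cauchy}
(\Phi,P)\prec L^{-1}\|\Phi\|\,\|\mathcal P\|.
\end{equation}
Opening the square and unfolding the first factor we get
\begin{equation}\label{square}
\|\mathcal P\|^2=\sum_{\ell,\ell'}\frac{x_\ell\overline{x_{\ell'}}}{\ell\ell'}\int_{\Gamma_H\backslash G}\sum_\gamma\left\langle\Psi(g,\cdot),\Psi(\gamma g,\gamma\,\cdot)\right\rangle\mathrm dg.
\end{equation}
Here $\gamma=\gamma_2\gamma_1^{-1}$, with $\gamma_1\in\Gamma_\ell/\Gamma$ and $\gamma_2\in\Gamma_H\backslash\Gamma_{\ell'}$. To each term we attach the integral vectors
$$
l'=\ell\,e_2^t\gamma,\qquad p'=\ell'\gamma^{-1}e_2,\qquad l'p'=\ell\ell'.
$$
Let $d_1=\gcd(\ell,l')$ and $d_2=\gcd(\ell',p')$.

A term is determined by $(p',l')$ and the row lattices $\Lambda=\mathbb Z^3\gamma_1^{-1}$ and $\Lambda'=\mathbb Z^3\gamma$. These satisfy
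$$
[\Lambda:\mathbb Z^3]=\ell,\qquad[\Lambda:\Lambda']=\ell',\qquad l'/\ell\in\Lambda',\qquad\Lambda'p'=\ell'\mathbb Z,
$$
and hence $\Lambda p'\subset\mathbb Z$. If $d_1=1$, then $\Lambda=\mathbb Z^3+\mathbb Zl'/\ell$. If $d_1=\ell$ and $\ell\nmid p'$, there are at most $\ell+1$ choices for $\Lambda$. The lattice $\Lambda$ determines $\Lambda'$ unless $\Lambda p'\subset\ell'\mathbb Z$. In that case $d_2=\ell'$ and $l'/\ell\notin\ell'\Lambda$, which leaves at most $\ell'+1$ choices for $\Lambda'$. Finally suppose that $\ell$ divides both $l'$ and $p'$. Then $\ell=\ell'=d_1=d_2$, and only $O(\ell)$ of the $O(\ell^2)$ lattices $\Lambda$ satisfy $\Lambda p'\subset\ell\mathbb Z$. This proves the next lemma.

\begin{lemma}\label{mult}
For given $\ell,\ell'$, a pair of vectors $(p',l')$ arises from $O(d_1d_2)$ terms of \eqref{square}.
\end{lemma}

We write $\|\mathcal P\|^2=\mathcal D+\mathcal O$. The diagonal $\mathcal D$ consists of the terms for which $(p',l')$ is the antiflag $\cc_0$ over $\mathbb Q$.

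\section{The diagonal}

\subsection{Local expansion of $\Psi$}
If $h\in H$ has bottom row $(c,d)$, then
\begin{equation}\label{X}
\mathcal X(h(p,l))=-\det h\;\frac{l_2(cp_1+dp_3)}{p_2(dl_1-cl_3)}.
\end{equation}
So for $\gamma\in\Gamma_H$ with bottom row $\mathbf a$, the function $v_{\mathbf a}=v(\gamma\,\cdot)$ depends only on the image of $\mathbf a$ in $\mathbb P^1(\mathbb F)$. Let $\mathcal V$ be the span of these functions. Suppose that $M>1$. When $l_2p_2\neq0$, the expression \eqref{X} is a non-constant M\"obius function of $(c:d)$, and therefore $\sum_{\mathbf a}v_{\mathbf a}=0$. Moreover $SL(2,\mathbb F)$ permutes the $v_{\mathbf a}$ doubly transitively. Hence $\mathcal V$ is its irreducible representation of dimension $M$, and
\begin{equation}\label{gram}
\|v_{\mathbf a}\|^2=1+O(1/M),\qquad\langle v_{\mathbf a},v_{\mathbf a'}\rangle=-\|v\|^2/M\quad(\mathbf a\neq\mathbf a').
\end{equation}

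Let $z$ vary in a small fixed neighbourhood $\mathcal U$ of $0$ in $\mathbb R^3$. For bounded $b\in B$ we write $bn(z)=n(b\cdot z)b''$ with $b''\in B$. Let $\zeta(s)=\operatorname{diag}(1,s,1)$ for $s>0$. We have $a(r)n(z)a(r)^{-1}=1+O(1/r)$, and $UAn_1B$ is open. So $\Psi(gn(z),\cdot)$ vanishes for all $z\in\mathcal U$ unless
\begin{equation}\label{coord}
g=h\,\zeta(s)\,n_1a(r)\,b,\qquad h\in H,
\end{equation}
with $s$ and $b$ in fixed compact sets. We choose, measurably, one $b$ for each coset of $H\zeta(\mathbb R_{>0})$ that occurs. Comparing middle rows shows that $s$ still lies in a fixed compact interval. Let $\mathcal G$ be the resulting set of the $g$ in \eqref{coord}.

The Haar measure on $\mathcal G$ has the form $\mathrm dh\,\mathrm d^\times s\,\mathrm d\mu(b)$. The total mass of $\mu$ is $O(r^4)$. Indeed the middle row $l$ of $g$ and the middle column $p$ of $g^{-1}$ have length $O(r)$, and this part of the quadric $lp=1$ has invariant volume $O(r^4)$.

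Let $g\in\mathcal G$, let $\gamma\in\Gamma_H$ have bottom row $\mathbf a$, and put $(c,d)=\mathbf ah$. Then
$$
\gamma gn(z)=\gamma h\,\zeta(s)\,n(X)\,a(r)\,b'',
$$
where $X=(1+z_1'/r,\,1+z_2'/r,\,z_2'/r+z_3'/r^2)$ and $z'=b\cdot z$. By \eqref{X},
$$
|\mathcal X(\gamma gn(z)\ff_0)|=s^{-2}|\sigma|\exp\left(r^{-1}\phi_r(b\cdot z,\sigma)\right),\qquad\sigma=\sigma(c,d)=\frac d{d-c},
$$
where
\begin{equation}\label{phi}
\phi_r(z,\sigma)=r\log\frac{\left(1+\frac{z_1}r\right)\left(1+(1-\frac1\sigma)\left(\frac{z_2}r+\frac{z_3}{r^2}\right)\right)}{\left(1+\frac{z_2}r\right)\left(1-(\sigma-1)\left(\frac{z_1}r+\frac{z_1z_2-z_3}{r^2}\right)\right)}=\sigma z_1-\frac{z_2}\sigma+O\left(\frac1r\right).
\end{equation}
The last estimate holds on compact sets together with all derivatives.

Next we examine the amplitude. Suppose that $f(\gamma gn(z))\neq0$. We compare with \eqref{adm} the $(3,3)$ entry of this matrix and the $(1,1)$ entry of its inverse. This gives $|d+cX_3|\asymp|d-c(X_1X_2-X_3)|\asymp R$, and hence $|d|\asymp|d-c|\asymp R$. So $(c,d)/R$ lies in a fixed compact subset of $\{d(d-c)\neq0\}$, and $\sigma$ lies in a fixed compact subset of $\mathbb R^\times$. On this set
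$$
a(R)^{-1}\gamma h\zeta(s)n(X)\in Uyn_1b_1,
$$
where $y\in A$ and $b_1\in B$ are smooth functions of $(c,d)/R$, $s$ and $X$. The $B$-coordinate in \eqref{adm} is $a(r)^{-1}b_1a(r)b''$, and this conjugation contracts the entries of $b_1$. Thus, after a smooth cut-off in $s$ and $z$, the amplitude is mild in $((c,d)/R,s,z)$.

We absorb $e^{i\tau\phi_r/r}$ into the amplitude, and expand it in a Fourier series in $(s,z)$ on a fixed box. Denoting the exponentials by $e_\nu$, we obtain
\begin{equation}\label{local}
\Psi(gn(z),\cdot)=\sum_{\nu\in\mathbb Z^4}e_\nu(s,z)\int e^{iK\phi_r(b\cdot z,\sigma)}\,\mathrm dF_{\nu,g}(\sigma).
\end{equation}
Here $F_{\nu,g}$ is a finitely supported $\mathcal V$-valued measure, whose Fourier transform is
\begin{equation}\label{Fhat}
\hat F_{\nu,g}(\alpha)=\int_0^r\varrho(\tau)s^{-2i(t+\tau)}E(h)\,\mathrm d\tau,\qquad E(h)=\sum_{\mathbf a\;\text{primitive}}\omega(\mathbf ah)v_{\mathbf a},
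\end{equation}
with
$$
\omega(\mathbf x)=w(\mathbf x/R)\,|\sigma(\mathbf x)|^{i(t+\tau)}e^{-i\alpha\sigma(\mathbf x)}.
$$
The weight $w$ depends on $\nu$, $\tau$, $b$ and $\det h$, but not on $s$, and $(1+|\nu|)^{100}w$ is mild.

\subsection{Poisson summation}
Let $\hgt(h)$ be the inverse square of the length of a shortest vector of $\mathbb Z^2h$. Let $w$ be mild, $1\leq R\leq Q$, and $|\alpha|\leq c_0t$ for a small constant $c_0$. We will show that
\begin{equation}\label{E}
\int_{\Gamma_H\backslash H}\|E(h)\|^2\hgt(h)\,\mathrm dh\prec R^2.
\end{equation}
We work on a Siegel domain, where $(c,d)h=(c\sqrt y,(cx+d)/\sqrt y)k$ with $y\geq1/2$ and $k\in O(2)$. The measure $\hgt(h)\mathrm dh$ is comparable to $\mathrm dx\,\mathrm dk\,\mathrm dy/y$. Since $\|E\|$ has period $1$ in $x$, we may average over $x\in[0,M]$. Note that $E$ vanishes unless $y\ll R^2$.

The terms with $c=0$ contribute $O(Q^{C\varepsilon})$. In the other terms we remove the primitivity by M\"obius inversion, putting $v_{\mathbf a}=0$ if $M>1$ divides $\mathbf a$. A common divisor $j\ll R$ replaces $R$ by $R/j$. So it is enough to prove \eqref{E} for the sum over all $c\neq0$ and $d$, with $1\ll R\leq Q$. By Poisson summation in $d$ this sum is
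$$
\sqrt y\sum_{c\neq0}\sum_m\hat v(c,m)\,e\left(\frac{cmx}M\right)\tilde\omega\left(c\sqrt y,\frac{m\sqrt y}M\right),
$$
where
$$
\hat v(c,m)=\frac1M\sum_{d\bmod M}v_{(c,d)}e\left(\frac{dm}M\right),\qquad\tilde\omega(\xi_1,\xi_2)=\int\omega((\xi_1,x)k)e(-x\xi_2)\,\mathrm dx.
$$
From \eqref{gram} we have $\|\hat v(c,m)\|^2\ll(c,M)/M$ and $\|\hat v(c,0)\|\ll(c,M)/M$.

The phase of $\omega$ is homogeneous of degree zero, and its angular derivative has size $t$. One integration by parts gives $\tilde\omega(\xi_1,0)\prec R^2/(t|\xi_1|)$. So the terms with $m=0$ add up to $\prec R^2/Q\leq R$, which suffices.

The terms with $|m|>Q^{10}$ are negligible. For the rest put
$$
\Omega(\xi)=\sup_{\xi_1\xi_2=\xi}|\tilde\omega(\xi_1,\xi_2)|^2.
$$
We group the terms by $n=cm$, and use Parseval's identity in $x$ and the divisor bound. Their contribution to \eqref{E} is
$$
\prec\sum_{0<|n|\leq Q^{12}}\frac{(n,M)}M\int_0^\infty\Omega\left(\frac{ny}M\right)\mathrm dy\prec\int_{\mathbb R}\Omega(\xi)\,\mathrm d\xi.
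$$
By the Sobolev inequality along the hyperbolas, the last integral is
$$
\ll\|\tilde\omega\|_2^2+\|(\xi_1\partial_1-\xi_2\partial_2)\tilde\omega\|_2^2=\|\omega\|_2^2+\|(\mathbf x\cdot\nabla+1)\omega\|_2^2\prec R^2,
$$
because $\mathbf x\cdot\nabla$ annihilates the phase. This proves \eqref{E}.

For $g\in\mathcal G$ and a non-negative operator $\mathsf B$ on $\mathcal V$ we define
$$
\mathcal Q_g(\mathsf B)=\sum_\nu(1+|\nu|)^{100}\,\frac1K\int\left\langle\mathsf B\hat F_{\nu,g}(\alpha),\hat F_{\nu,g}(\alpha)\right\rangle\left(1+\frac{\alpha^2}{K^2}\right)^{-2J}\mathrm d\alpha,
$$
where $J$ is an integer, large in terms of $\varepsilon$. Since $t/K\geq Q^{\varepsilon/2}$, the range $|\alpha|>c_0t$ is negligible. For smaller $\alpha$ we apply Plancherel's formula in $\log s$ to \eqref{Fhat}, then use \eqref{E}, and finally integrate over $b$. The same argument with $z=0$ and $\alpha=0$ bounds $\Psi$ itself.

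\begin{lemma}\label{mean}
Let $f$ be admissible at a scale $1\leq R\leq Q$. Then $\mathcal Q_g=0$ unless $\hgt(h)\ll R^2$, and
$$
\int_{\Gamma_H\backslash\mathcal G}\mathcal Q_g(I)\hgt(h)\,\mathrm dg\prec R^2r^4,\qquad\|\Psi\|^2=\int_{\Gamma_H\backslash G}\|\Psi(g,\cdot)\|^2\mathrm dg\prec R^2r^4.
$$
\end{lemma}

\subsection{Conclusion}
In $\mathcal D$ we have $l'=m_1e_2^t$ and $p'=m_2e_2$, with $m_1m_2=\ell\ell'$. For given $(m_1,m_2)$ the sum over $\gamma$ is a Hecke operator for $\Gamma_H$. By Lemma~\ref{mult} its degree, and hence its norm, is $O(d_1d_2)$. So the terms with $\ell=\ell'$ contribute $O(L\|\Psi\|^2)$, and so do the terms with $d_1d_2\leq2L$.

There remains the case $\ell\neq\ell'$ and $(m_1,m_2)=\pm(\ell,\ell')$. Here $\gamma_{22}=\pm1$, and the corner block of $\ell\gamma$ runs once over the integral matrices of determinant $\pm\ell\ell'$ modulo $\Gamma_H$. We open $\Psi$ and sort these matrices by the gcd $m$ of the bottom row. This gives
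$$
\sum_\gamma\Psi(\gamma g,\gamma\ff)=\sum_{m|\ell\ell'}m\sum_{\gamma\in U(\mathbb Z)\backslash\Gamma_H}f(y_m\gamma g)v(y_m\gamma\ff),\qquad y_m=\operatorname{diag}\left(\pm\frac{\ell'}m,\pm1,\frac m\ell\right).
$$
The function $f(y_m\,\cdot)$ is admissible at the scale $R\ell/m\in[1,Q]$, and $v(y_m\,\cdot)$ is a unimodular multiple of $v$. By Lemma~\ref{mean} the whole sum has norm $\prec LRr^2$.

\begin{lemma}\label{diag}
We have $\mathcal D\prec LR^2r^4$.
\end{lemma}

\section{Evaluation of character sums}\label{char}

For an antiflag $\cc=(p_0,l_0)=\gamma^{-1}\cc_0$ over $\mathbb F$, let $\mathcal V_\cc=\{\xi(\gamma\,\cdot):\xi\in\mathcal V\}$. This space is spanned by the functions
\begin{equation}\label{va}
v_a(p,l)=\chi\left(\frac{(l_0p)(lp_a)}{(lp_0)(l_ap)}\right),
\end{equation}
where $p_a$ runs over the points of the line $l_0$, and $l_a$ is the line joining $p_a$ to $p_0$. Let $\Pi_\cc$ be the orthogonal projection onto $\mathcal V_\cc$. We will estimate $\|\Pi_\cc\Pi_{\cc'}\|$ for $\cc'=(p_0',l_0')\neq\cc$. We may assume that $M$ is large. Call $\cc$ and $\cc'$ \emph{orthogonal} if $l_0p_0'=l_0'p_0=0$. Note that interchanging points and lines only replaces $\chi$ by $\bar\chi$ in \eqref{va}.

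We need one consequence of Deligne's work. Let $\mathbb E$ be a finite field, and let $g_{\mathbb E}$ denote its Gauss sums divided by $|\mathbb E|^{1/2}$. If $(\alpha_i)$ and $(\beta_j)$ are different multisets of boundedly many characters of $\mathbb E^\times$, then
\begin{equation}\label{katz}
\sum_\theta\theta(y)\prod_ig_{\mathbb E}(\theta\alpha_i)\prod_j\overline{g_{\mathbb E}(\theta\beta_j)}\ll|\mathbb E|^{1/2}\qquad(y\in\mathbb E^\times).
\end{equation}
For disjoint multisets this is the bound for hypergeometric sums \cite[Theorem 8.4.2]{K}. Cancelling a common character changes only one term.

\subsection{Coordinates}
Suppose first that $\cc$ and $\cc'$ are not orthogonal, say $l_0p_0'\neq0$. We will show that $\|\Pi_\cc\Pi_{\cc'}\|\ll1/M$. Choose coordinates in which
$$
l_0=e_3^t,\qquad p_0'=e_3,\qquad p_0=(\mathbf u,1),\qquad l_0'=(-\mathbf w,1).
$$
Only the flags $p=(\mathbf p,1)$, $l=(-\mathbf l,1)$ with $\mathbf l\mathbf p=1$ contribute to inner products between $\mathcal V_\cc$ and $\mathcal V_{\cc'}$. On these flags the two spaces are spanned by
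$$
v_{\mathbf a}=\chi\left(\frac{\mathbf l\mathbf a}{(1-\mathbf l\mathbf u)\det(\mathbf a,\mathbf p-\mathbf u)}\right),\qquad
v_{\mathbf a}'=\chi\left(\frac{(1-\mathbf w\mathbf p)(\mathbf w-\mathbf l)\mathbf a}{\det(\mathbf a,\mathbf p)}\right),
$$
with $\mathbf a\in\mathbb P^1(\mathbb F)$.

Let $\mathbf w=0$. Translation by $\mathbf u$ maps $v_{\mathbf a}'$ to $\chi(-1)v_{\mathbf a}$, and it commutes with the stabilizer of $\mathbf u$ in $GL(2,\mathbb F)$. Under this stabilizer $\mathcal V_{\cc'}$ is the sum of $\mathbb Cv_{\mathbf u}'$ and an irreducible space of dimension $M-1$. By Schur's lemma and \eqref{gram}, it suffices to show that $\langle v_{\mathbf a},v_{\mathbf a}'\rangle\ll1/M$ for every $\mathbf a$. Fix $p$ off the line joining $p_0$ and $p_0'$. For all but one of the lines $l$ through $p$, the product $v_{\mathbf a}\overline{v_{\mathbf a}'}$ is a constant multiple of $\chi(lp_0'/lp_0)$. So its sum over $l$ is $O(1)$. There are $O(M)$ other points $p$, and the bound follows. The case $\mathbf u=0$ is dual to this one.

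In the remaining case we may take $\mathbf u=e_1$, and either $\mathbf w=(s,0)$ with $s\neq0$, or $\mathbf w=(0,1)$. Let $v_*=v_{e_1}$, and let $v_*'=v'_{\mathbf a}$ with $\mathbf w\mathbf a=0$. We first treat the orthogonal complements of these two vectors.

\subsection{Fourier analysis on $GL(2,\mathbb F)$}
In this subsection we put
$$
n_x=\begin{pmatrix}1&x\\&1\end{pmatrix},\quad\bar n_x=\begin{pmatrix}1&\\x&1\end{pmatrix},\quad d_y=\begin{pmatrix}1&\\&y\end{pmatrix},\quad\iota=\begin{pmatrix}&1\\1&\end{pmatrix}.
$$
The map $g\mapsto(ge_1,e_1^tg^{-1})$ identifies $SL(2,\mathbb F)=GL(2,\mathbb F)/\{d_y\}$ with the set $\mathbf l\mathbf p=1$. In suitable coordinates on this set our functions are monomials. Indeed direct substitution gives
$$
v_{e_2}(\bar n_xn_y\bar n_z)=\bar\chi(-xyz),\qquad v^\circ(n_x\bar n_yn_z)=\chi(xyz),
$$
where $v^\circ$ denotes $v'_{e_1}$ for $\mathbf w=(1,0)$. The two functions vanish outside these charts, which are injective for $y\neq0$. Unit vectors $\xi\in\mathcal V_\cc$ and $\xi'\in\mathcal V_{\cc'}$ orthogonal to $v_*$ and $v_*'$ have the form
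$$
\xi=\sum_xF(x)\,n_xv_{e_2},\qquad\xi'=h\sum_xF'(x)\,\bar n_xv^\circ,\qquad\sum F=\sum F'=0.
$$
Here $h=s^{-1}I$ if $\mathbf w=(s,0)$, and $h=\iota$ if $\mathbf w=(0,1)$.

Let $\rho$ be a principal series or cuspidal representation, with central character $\omega_\rho$. It is attached to a character $\theta$ of $\mathbb E^\times$, where $\mathbb E=\mathbb F\times\mathbb F$ or $\mathbb E=\mathbb F_{M^2}$. At a non-scalar matrix its character is $\pm\sum\theta(z)$, summed over the $z\in\mathbb E$ with the same trace and norm as the matrix. The sign depends only on $\mathbb E$ (see \cite{PS}). Let $\mathsf w$ be a unit vector with $n_x\mathsf w=e(x/M)\mathsf w$. Put $\mathsf w_y=d_y\mathsf w$ and $\mathsf w_y'=d_y\iota\mathsf w$, and
$$
\mathsf e_\mu=\frac1{\sqrt{M-1}}\sum_y\bar\mu(y)\mathsf w_y,\qquad\mathsf e_\mu'=\frac1{\sqrt{M-1}}\sum_y\bar\mu(y)\mathsf w_y'.
$$
These are unit vectors on which $d_y$ acts by $\mu(y)$. The matrix $d_y\iota n_x$ has trace $xy$ and determinant $-y$. Therefore
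$$
\gamma(\mu):=\langle\mathsf e_\mu',\mathsf e_\mu\rangle=\frac1M\sum_{x,y}\bar\mu(y)e\left(-\frac xM\right)\operatorname{tr}\rho(d_y\iota n_x)=\pm\mu(-1)\,g_{\mathbb E}\left(\bar\theta\cdot\mu\circ\mathrm N\right).
$$
Call $\rho$ \emph{good} if it is cuspidal, or if $\theta=(\theta_1,\theta_2)$ with $\theta_i\neq1,\chi$. There are $M^2+O(M)$ good representations. In them the weights $1$ and $\chi$ occur once, so that $\mathsf e_\mu'=\gamma(\mu)\mathsf e_\mu$ for $\mu=1,\chi$.

Let $\hat\xi(\rho)=\sum_{g\in SL(2,\mathbb F)}\xi(g)\rho(g)\mathsf e_1$. Up to a Gauss sum independent of $\rho$, the operator $\sum\chi^{\pm1}(x)n_x$ maps $\mathsf e_\mu$ to $\mathsf e_{\mu\chi^{\pm1}}$, and $\sum\chi^{\pm1}(x)\bar n_x$ maps $\mathsf e_\mu'$ to $\mathsf e'_{\mu\chi^{\mp1}}$. Applying three such operators in turn, we find for good $\rho$ that
$$
\hat\xi(\rho)=M^{3/2}\frac{\gamma(\chi)^2}{\gamma(1)^2}\sum_yC(y)\mathsf w_y,\qquad
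\hat\xi'(\rho)=M^{3/2}\frac{\gamma(1)}{\gamma(\chi)^2}\,\rho(h)\sum_yC'(y)\mathsf w_y'.
$$
The coefficients do not depend on $\rho$. For example $C(y)$ is a unimodular constant times $(M-1)^{-1/2}\bar\chi(y)\sum F(x)e(xy/M)$. By \eqref{gram}, both $\sum|C|^2$ and $\sum|C'|^2$ are $1+O(1/M)$.

In the Plancherel formula a good $\rho$ has the weight
$$
\frac{\dim\rho}{|\mathcal F|\,|SL(2,\mathbb F)|}=M^{-5}(1+O(1/M)).
$$
So the good representations carry all but $O(1/M)$ of $\|\xi\|^2$ and of $\|\xi'\|^2$. By Cauchy's inequality the other representations contribute $O(1/M)$ to $\langle\xi,\xi'\rangle$, and
$$
\langle\xi,\xi'\rangle=\frac1{M^2}\sum_{\rho\;\text{good}}\gamma(\chi)^4\,\overline{\gamma(1)}^3\Bigl\langle\sum C(y)\mathsf w_y,\,\rho(h)\sum C'(y)\mathsf w_y'\Bigr\rangle+O\left(\frac1M\right).
$$
If $h=\iota$ we use $\iota\mathsf w_y'=\omega_\rho(y)\mathsf w_{1/y}$. If $h$ is a scalar we pass to the vectors $\mathsf e_\mu$ and $\mathsf e_\mu'$. In both cases the form in $C$ and $C'$ becomes diagonal, with entries
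$$
\frac1{M^2}\sum_{\rho\;\text{good}}\gamma(\chi)^4\,\overline{\gamma(1)}^3\,\overline{\gamma(\mu)}^j\omega_\rho(y),\qquad j\in\{0,1\},\quad y\in\mathbb F^\times.
$$
Each $\rho$ comes from two characters $\theta$, and we complete the sums over $\theta$ by adding $O(M)$ terms. The cuspidal part is then a sum of the form \eqref{katz} over $\mathbb F_{M^2}$. The principal series part is the square of such a sum over $\mathbb F$. The multisets differ because $\chi\neq1$. So both parts are $O(M)$, and $\langle\xi,\xi'\rangle\ll1/M$.

\subsection{The two remaining vectors}
We now show that $\|\Pi_{\cc'}v_*\|\ll1/M$. The bound for $\Pi_\cc v_*'$ follows by duality. Writing $\mathbf p=(p_1,p_2)$ and $\mathbf l=(l_1,l_2)$, we have $v_*=\chi(l_1/((1-l_1)p_2))$.

If $\mathbf w=(0,1)$, the matrices $n_x$ fix $\cc'$ and $v_*$. So the projection is a multiple of $v_{e_1}'$, and
$$
|\mathcal F|\langle v_*,v_{e_1}'\rangle=\pm M\sum_{l_1,p_2\neq0}\bar\chi((1-l_1)(1-p_2))=\pm M.
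$$
If $\mathbf w=(s,0)$, the matrices $d_y$ fix $\cc'$, and $v_*$ is an eigenvector for them. The corresponding eigenspace of $\mathcal V_{\cc'}$ is spanned by $v_{e_1}'$ and $v_{e_2}'$. Summing over $p_1$ gives $\langle v_*,v_{e_1}'\rangle=0$. With $(x,y,z)=(l_1,sp_1,1/(p_1l_1))$, and with $\mathsf J$ denoting Jacobi sums, we have
$$
|\mathcal F|\langle v_*,v_{e_2}'\rangle=\pm(M-1)\sum_{xyz=s}\bar\chi((1-x)(1-y)(1-z))=\pm\sum_\mu\mathsf J(\mu,\bar\chi)^3\bar\mu(s).
$$
This is $O(M^2)$ by \eqref{katz}. As $|\mathcal F|\asymp M^3$, the non-orthogonal case is complete.

\subsection{Orthogonal antiflags}
Here we may take $\cc=(e_3,e_3^t)$ and $\cc'=(e_2,e_2^t)$. Then
$$
v_a=\chi\left(\frac{p_3(al_1+l_2)}{l_3(p_1-ap_2)}\right),\qquad a\in\mathbb P^1(\mathbb F),
$$
and $v_a'$ is obtained by interchanging the indices $2$ and $3$. The diagonal torus preserves both spaces, and its weights on them are
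$$
\chi\left(\frac{y_3^2}{y_1y_2}\right)\mu\left(\frac{y_1}{y_2}\right)\qquad\text{and}\qquad\chi\left(\frac{y_2^2}{y_1y_3}\right)\mu'\left(\frac{y_1}{y_3}\right).
$$
The only common weight is given by $\mu=\mu'=\bar\chi^3$. So $\Pi_\cc\Pi_{\cc'}$ has rank at most two. We will show that its norm is $O(M^{-1/2})$.

If $\chi^3=1$, the common weight spaces are spanned by $v_0,v_\infty$ and by $v_0',v_\infty'$. Each of the four products is $\chi$ of a monomial in which $l_3$ has exponent $-1$ or $-2$. For $p_1p_2p_3\neq0$ the sum over $l$ is a non-trivial Jacobi sum, up to $O(1)$. So the four inner products are $O(M^{-1/2})$.

If $\chi^3\neq1$, the common weight spaces are spanned by $\sum\bar\chi^3(a)v_a$ and $\sum\bar\chi^3(a)v_a'$. Hence $\|\Pi_\cc\Pi_{\cc'}\|\asymp M|\langle v_1,v_1'\rangle|$. We have
$$
v_1\overline{v_1'}=k(p_2,l_2)\overline{k(p_3,l_3)},\qquad k(p,l)=\chi\left(\frac{l(l_1+l)}{p(p_1-p)}\right).
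$$
The flags with $p_1=0\neq l_1$ contribute $|\mathsf J(\chi^3,\chi)|^2$ to the sum, and so do those with $l_1=0\neq p_1$. There are $O(M)$ flags with $p_1=l_1=0$. For the rest we take $p_1=l_1=1$, and write $p_2l_2=-1/(1+w)$ and $p_3l_3=-1/(1+1/w)$. The substitution $p=1/(1+x)$ gives
$$
\sum_{pl=-1/(1+w)}k(p,l)=\bar\chi^2(1+w)\mathcal K(w),\qquad\mathcal K(w)=\sum_{x\neq0}\chi^3(1+x)\chi(1-w/x).
$$
The missing value $w=-1$ costs $|\mathcal K(-1)|^2\ll M$. So up to $O(M)$, the sum $|\mathcal F|\langle v_1,v_1'\rangle$ equals
$$
\sum_{w\neq0}\bar\chi^2(w)\mathcal K(w)\overline{\mathcal K(1/w)}=\frac1{M-1}\sum_\mu\mathsf J(\mu,\chi^3)\mathsf J(\mu,\chi)\mathsf J(\mu\chi^2,\bar\chi^3)\mathsf J(\mu\chi^2,\bar\chi).
$$
This is $O(M^{3/2})$, by \eqref{katz} with the multisets $(1,1,\chi^2,\chi^2)$ and $(\chi^3,\chi,\bar\chi,\chi)$.

\subsection{Conclusion}
Let $\mathsf B_\cc=(\Pi_{\cc_0}\Pi_\cc\Pi_{\cc_0})^{1/2}$, viewed as an operator on $\mathcal V$. There are $M(M+1)$ antiflags orthogonal to $\cc_0$, and for each of them $\operatorname{tr}\mathsf B_\cc\ll M^{-1/2}$. The sum of these operators commutes with $SL(2,\mathbb F)$, so it is a scalar on the $M$-dimensional space $\mathcal V$.

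\begin{lemma}\label{finite}
We always have $\|\mathsf B_\cc\|\leq1$. If $\cc$ is neither equal nor orthogonal to $\cc_0$, then $\|\mathsf B_\cc\|\ll1/M$. The sum of $\mathsf B_\cc$ over the antiflags orthogonal to $\cc_0$ has norm $O(M^{1/2})$.
\end{lemma}

\section{The oscillatory integral}\label{osc}

Let $g,g'\in\mathcal G$ have the coordinates $b,b'$ in \eqref{coord}. We put $\beta=b'b^{-1}$ and
$$
\delta=\delta(g,g')=\max\left\{r^{-1},|\beta_{21}|,|\beta_{32}|,|\beta_{31}|^{1/2}\right\},\qquad\eta(\delta)=\min\left\{1,\frac1{K\delta^4}\right\}.
$$
The matrix $\beta_\delta=a(\delta)^{-1}\beta a(\delta)$ lies in a fixed compact subset of $B$. It follows that $\delta(g,g')\asymp\delta(g',g)$. Let $\rho(\sigma,\sigma',z)$ be smooth, and supported where $z\in\mathcal U$ and $\sigma,\sigma'$ lie in a fixed compact subset of $\mathbb R^\times$. We will prove, for $\mathcal U$ small enough, that
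\begin{multline}\label{bil}
\int F(\sigma)\overline{F'(\sigma')}\,\rho\,e^{iK(\phi_r(b\cdot z,\sigma)-\phi_r(b'\cdot z,\sigma'))}\,\mathrm d\sigma\,\mathrm d\sigma'\,\mathrm dz\\
\ll\frac{\eta(\delta)}K\|\rho\|_{C^{30}}\|F\|_2\|F'\|_2.
\end{multline}

\subsection{A general bound}
Let $\rho_0(\sigma,\sigma',z)$ be a fixed cut-off function. Let $\Theta$ be a real phase which, near the support of $\rho_0$, has bounded derivatives and satisfies
\begin{equation}\label{nondeg}
|\Theta_z|+\left|\det\begin{pmatrix}\Theta_{\sigma\sigma'}&\Theta_{\sigma z}\\\Theta_{z\sigma'}&\Theta_{zz}\end{pmatrix}\right|\gg1.
\end{equation}
Then for $Y\gg1$ we have
\begin{equation}\label{AF}
\int F(\sigma)\overline{F'(\sigma')}\rho_0\,e^{iY\Theta}\,\mathrm d\sigma\,\mathrm d\sigma'\,\mathrm dz\ll Y^{-2}\|F\|_2\|F'\|_2.
\end{equation}
This is a local form of a theorem of Asada and Fujiwara \cite{AF}, and we include a proof. Cut $F$ smoothly into pieces of length $Y^{-1/2}$ and expand each piece in a Fourier series. This writes $F$ as a combination of the functions
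$$
Y^{1/4}\psi\left(Y^{1/2}(\sigma-\sigma_0)\right)e^{-iY\alpha\sigma},
$$
with coefficients of $\ell^2$-norm $O(\|F\|_2)$. Here $\psi$ is a fixed bump function, and $(\sigma_0,\alpha)$ runs over a grid of mesh $\asymp Y^{-1/2}$. Do the same for $F'$, and cut $z$ smoothly into cubes of side $Y^{-1/2}$ with centres $z_0$. By Taylor expansion and integration by parts, each of the resulting integrals is
$$
\ll Y^{-2}\left(1+Y^{1/2}\left|(\Theta_\sigma-\alpha,\,\Theta_{\sigma'}+\alpha',\,\Theta_z)\right|\right)^{-20},
$$
where the derivatives are taken at $(\sigma_0,\sigma_0',z_0)$.

Fix $(\sigma_0,\alpha)$. By \eqref{nondeg}, the set where $\Theta_z$ is small is covered by $O(1)$ balls, on each of which $(\sigma',z)\mapsto(\Theta_\sigma,\Theta_z)$ is bi-Lipschitz. So the sum of the above bounds over $(\sigma_0',\alpha',z_0)$ is $O(Y^{-2})$. The same holds with the roles of $\sigma$ and $\sigma'$ reversed, and Schur's test gives \eqref{AF}.

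\subsection{The limiting phase}
Let $\phi_\infty(z,\sigma)=\sigma z_1-z_2/\sigma$, and let $\beta\in B$ be non-diagonal. We check that the left side of \eqref{nondeg} does not vanish at $z=0$ for
$$
\Theta=\phi_\infty(z,\sigma)-\phi_\infty(\beta\cdot z,\sigma').
$$
Write $\beta=y\bar n$ with $y\in A$, and let $(u,v,w)=(\bar n_{21},\bar n_{32},\bar n_{31})\neq0$. With $w'=uv-w$, the point $z'=\bar n\cdot z$ has
$$
z_1'=\frac{z_1+v(z_1z_2-z_3)}{1+uz_1+w'(z_1z_2-z_3)},\qquad z_2'=\frac{z_2+uz_3}{1+vz_2+wz_3}.
$$
Suppose that $\Theta_z=0$ at $z=0$. Then the coefficients of $z_i$ and of $z_i'$ in $\Theta$ are opposite, for $i=1,2$. Conjugating by $A$ and rescaling $\sigma$ and $\sigma'$, we may assume that we are at $\sigma=\sigma'=1$ and that
$$
\Theta=\sigma z_1+z_2/\sigma-\sigma'z_1'-z_2'/\sigma'.
$$
The vanishing of $\Theta_{z_3}$ now gives $u=v$. The determinant in \eqref{nondeg} is
$$
\det\begin{pmatrix}0&1&-1&0\\-1&2u&-u&-w'-u^2\\1&-u&2u&w+u^2\\2u&-w'-u^2&w+u^2&2u^3\end{pmatrix}=-2u^4-(2w-u^2)^2\neq0.
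$$

\subsection{Rescaling}
In \eqref{bil} we take $b\cdot z$ as the new variable $z$, and separate $\sigma$ and $\sigma'$ from $\rho$ by Fourier inversion. By \eqref{phi}, the $z_1$-derivative of $\phi_r(z,\sigma_1)-\phi_r(z,\sigma_2)$ has size $|\sigma_1-\sigma_2|$. Integration by parts then shows that $\int F(\sigma)e^{iK\phi_r(z,\sigma)}\mathrm d\sigma$ has local $L^2$-norm $O(K^{-1/2}\|F\|_2)$. So Cauchy's inequality proves \eqref{bil} when $K\delta^4\ll1$.

Now let $K\delta^4$ be large. Since $K\leq r^4$, the number $\delta r$ is also large, and $\beta_\delta$ stays at a distance $\gg1$ from $A$. Put $\tilde z=(\delta z_1,\delta z_2,\delta^2z_3)$. By \eqref{phi} we have $\phi_r(z,\sigma)=\delta^{-1}\phi_{\delta r}(\tilde z,\sigma)$. So the phase becomes
$$
\frac K\delta\left(\phi_{\delta r}(\tilde z,\sigma)-\phi_{\delta r}(\beta_\delta\cdot\tilde z,\sigma')\right).
$$
We insert a fixed cut-off $\rho_0(\sigma,\sigma',\tilde z)$ equal to $1$ on the support of $\rho$, and write the amplitude as an integral of the functions $e(\nu\cdot z)$.

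Suppose that $|\nu|\leq c_1K\delta$ for a small constant $c_1$. Then $e(\nu\cdot z)$ adds to the expression in brackets a linear function of $\tilde z$ with coefficients $O(c_1)$. By the last subsection and compactness, \eqref{nondeg} holds uniformly once $\mathcal U$, $c_1$ and $1/(\delta r)$ are small enough. So \eqref{AF} bounds the bilinear form by $\delta^{-4}(K/\delta)^{-2}\ll K^{-2}\delta^{-4}$. If $|\nu|>c_1K\delta$, we use the trivial bound $\delta^{-4}\ll|\nu|^4K^{-2}\delta^{-4}$. Integrating over $\nu$ completes the proof of \eqref{bil}.

\subsection{Conclusion}
Fix a bump function $\kappa_0$ of mass one on $\mathcal U$. We insert \eqref{local} for $g$ and for $g'$, and write each measure as $F_{\nu,g}=(1-K^{-2}\partial_\sigma^2)^JF$. Then $K^{-1}\|F\|_2^2$ is a constant multiple of the corresponding $\alpha$-integral in $\mathcal Q_g(I)$. After a smooth cut-off in $\sigma$, moving the differential operator onto $e^{iK\phi_r}$ produces an amplitude with bounded derivatives. So \eqref{bil} applies.

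For $\gamma\in GL(3,\mathbb F)$, consider the pairing $\langle\xi,\xi'(\gamma\,\cdot)\rangle$ on $\mathcal V\times\mathcal V$. Its singular value decomposition diagonalizes $\mathsf B_{\gamma^{-1}\cc_0}$ on one side and $\mathsf B_{\gamma\cc_0}$ on the other, and the eigenvalues are the singular values. We apply \eqref{bil} to each coordinate, and then Cauchy's inequality to the sums over $\nu$.

\begin{lemma}\label{pair}
For $g,g'\in\mathcal G$ and $\gamma\in GL(3,\mathbb F)$ we have
\begin{multline*}
\int\kappa_0(z)\left\langle\Psi(gn(z),\cdot),\Psi(g'n(z),\gamma\,\cdot)\right\rangle\mathrm dz\\
\ll\eta(\delta(g,g'))\left(\mathcal Q_g(\mathsf B_{\gamma^{-1}\cc_0})+\mathcal Q_{g'}(\mathsf B_{\gamma\cc_0})\right).
\end{multline*}
\end{lemma}

\section{A counting problem}

In the off-diagonal part of \eqref{square} we replace $g$ by $gn(z)$, average against $\kappa_0$, and apply Lemma~\ref{pair}. Either factor of $\|\mathcal P\|^2$ could have been unfolded, so the two terms in the lemma give comparable contributions. Since $\gamma^{-1}\cc_0=(p',l')$, we obtain
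\begin{equation}\label{O}
\mathcal O\ll\max_{\ell,\ell'}\int_{\Gamma_H\backslash\mathcal G}\sum_\delta\eta(\delta)\,\mathcal Q_g\Bigl(\sum_{\gamma\in\mathcal N(g,\delta)}\mathsf B_{(p',l')}\Bigr)\mathrm dg.
\end{equation}
Here $\delta$ runs over the dyadic numbers with $1/r\leq\delta\ll1$. The set $\mathcal N(g,\delta)$ consists of the off-diagonal terms with $\gamma g\in\mathcal G$ and $\delta(g,\gamma g)\leq\delta$.

\subsection{Sizes of the variables}
Write $g$ as in \eqref{coord}, with $h$ reduced and $\hgt(h)\ll R^2$. Put
$$
g_\delta=gb^{-1}a(\delta)=h\,\zeta(s)\,n_1a(\delta r),\qquad Z=(\delta r)^2\hgt(h)^{1/2}.
$$
Then $\|g_\delta^{\pm1}\|\ll\delta r\hgt(h)^{1/2}$. Let $\gamma\in\mathcal N(g,\delta)$, and note that $\det\gamma\asymp1$. By \eqref{coord} for $\gamma g$, the vectors $l'g_\delta$ and $g_\delta^{-1}p'$ are $O(L)$ times $(0,1,\delta r)\beta_\delta$ and $\beta_\delta^{-1}(-\delta r,1,0)^t$. So they have length $O(L\delta r)$. In particular
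\begin{equation}\label{size}
|l'|,\,|p'|\ll LZ.
\end{equation}

Choose a reduced basis of $\mathbb Z^3$ for the norm $|xg_\delta|$. The lengths $\lambda_i$ of its vectors satisfy $\lambda_i^{\pm1}\ll\delta r\hgt(h)^{1/2}$. Fix $d_1$ and $d_2$, and let $l_i$ and $p_i$ be the coordinates of $l'/d_1$ and $p'/d_2$ in this basis and its dual. Then $l_i\ll L\delta r/(d_1\lambda_i)$ and $p_i\ll L\delta r\lambda_i/d_2$. Since $d_1,d_2\leq2L$, we get
\begin{equation}\label{eq}
\sum_{i=1}^3l_ip_i=\frac{\ell\ell'}{d_1d_2},\qquad l_i,\;p_i,\;l_ip_i\ll X:=\frac{L^2Z}{d_1d_2}.
\end{equation}

\subsection{Three counts}
We first count all solutions of \eqref{eq}. Some product $l_jp_j$ is non-zero. By the divisor bound, each of the other two pairs $(l_i,p_i)$ has $\prec X$ possible values, including those with $l_ip_i=0$. These leave $\prec1$ values for $(l_j,p_j)$. By Lemma~\ref{mult},
\begin{equation}\label{c1}
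|\mathcal N(g,\delta)|\prec L^4Z^2.
\end{equation}

Next suppose that the antiflag $(p',l')$ is prescribed modulo $M$. Then the idempotent matrix $p'l'/(\ell\ell')$ is prescribed modulo $M$, and so are the products $l_ip_i$. Choose $j$ with $M\nmid l_jp_j$. For $i\neq j$, a non-zero product $l_ip_i$ has $O(1+X/M)$ possible values. These products determine $l_jp_j$, and all the non-zero products can be factored in $\prec1$ ways. Now $(l_j,p_j)$ fixes every coordinate modulo $M$. So a pair with $l_ip_i=0$ also has $O(1+X/M)$ possible values. The number of terms with a prescribed antiflag is therefore
\begin{equation}\label{c2}
\prec\max_{d_1,d_2}\,d_1d_2\left(1+\frac XM\right)^2\ll L^2+\frac{L^4Z^2}{M^2}.
\end{equation}

Finally suppose that the middle entries of $l'$ and $p'$ are both zero. Then $p'$ lies in $\mathbb Ze_1+\mathbb Ze_3$, and $l'$ is determined by its restriction to this lattice. We use a reduced basis of this lattice for the norm $|g_\delta^{-1}x|$, and obtain \eqref{eq} with two terms in place of three. So the number of such terms is
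\begin{equation}\label{c3}
\prec\max_{d_1,d_2}\,d_1d_2X=L^2Z.
\end{equation}

\subsection{Conclusion}
We combine these counts with Lemma~\ref{finite}. Let $M>1$. By \eqref{c1}, the terms for which $(p',l')$ is neither equal nor orthogonal to $\cc_0$ modulo $M$ contribute $\prec L^4Z^2/M$ to the norm of the inner sum in \eqref{O}. The terms counted in \eqref{c3} contribute $\prec L^2Z/M^{1/2}$, by the bound for a single orthogonal antiflag in Section~\ref{char}.

For every other term, $l'$ or $p'$ has a non-zero entry divisible by $M$. Here we use that the term is off-diagonal. By \eqref{size} this forces $M\ll LZ$, and then \eqref{c2} is $O(L^4Z^2/M^2)$. Summing the non-negative operators $\mathsf B_\cc$ over $\cc_0$ and the antiflags orthogonal to it, we see that these terms contribute $\prec L^4Z^2/M^{3/2}$.

Now $\eta(\delta)\leq1$ and $\eta(\delta)Z^2\leq r^4\hgt(h)/K$. Hence
$$
\eta(\delta)\Bigl\|\sum_{\gamma\in\mathcal N(g,\delta)}\mathsf B_{(p',l')}\Bigr\|\prec1+\eta(\delta)\frac{L^4Z^2}M\ll\left(1+\frac{r^4L^4}{MK}\right)\hgt(h).
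$$
For $M=1$ this follows from \eqref{c1} alone. We substitute in \eqref{O} and use Lemma~\ref{mean}.

\begin{lemma}\label{off}
We have
$$
\mathcal O\prec R^2r^4\left(1+\frac{r^4L^4}{MK}\right).
$$
\end{lemma}

\section{Conclusion}

Lemmas~\ref{diag} and \ref{off} give
$$
\|\mathcal P\|^2\prec R^2r^4\left(L+\frac{r^4L^4}{MK}\right).
$$
From \eqref{cauchy}, Lemma~\ref{norm} and the relation $N=RrMK$ we get
$$
\frac{(MK)^6}{r^2}|(\Phi,P)|^2\prec N^2(MK)^3\left(\frac1L+\frac{r^4L^2}{MK}\right)=N^2\mathcal M.
$$
By Lemma~\ref{period} and duality, this proves \eqref{goal} and \eqref{goal0}. We apply these bounds to each $N/d$ and use Minkowski's inequality. This gives
$$
\int_0^r|S(N,t+\tau)|^4\mathrm d\tau\prec N^2\mathcal M,\qquad\text{respectively}\qquad|S(N,t_0)|^4\prec N^2\mathcal M.
$$

It remains to choose the parameters in \eqref{par}. If $t\geq M^{1/4}$, we take
$$
r=(Mt)^{1/5},\qquad K=t/r,\qquad L=L_0.
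$$
Then $MK=r^4$ and $\mathcal M\ll(Mt)^{12/5}$. If $M^\varepsilon\leq t<M^{1/4}$, we take
$$
r=t,\qquad K=1,\qquad L=L_0(M/t^4)^{1/3},
$$
and then $\mathcal M\ll M^{8/3}t^{4/3}$. The same choice of $L$ in \eqref{goal0} gives $\mathcal M\prec M^{8/3}$.

In both cases $r=\min\{t,(Mt)^{1/5}\}$. So, with $T$ and $\Delta$ as in Theorem~\ref{thm2} and $Q=MT$,
$$
\int_{T-Q^\varepsilon-1}^{T+\Delta+Q^\varepsilon}|S(N,t)|^4\mathrm dt\prec N^2\left((MT)^{12/5}+M^{8/3}T^{4/3}\right).
$$
Applying H\"older's inequality in \eqref{afe} and renaming $\varepsilon$, we obtain Theorems~\ref{thm1} and \ref{thm2}.

\begin{thebibliography}{99}

\bibitem{ALM} K. Aggarwal, W. H. Leung and R. Munshi, \emph{Short second moment bound and subconvexity for $GL(3)$ $L$-functions}, arXiv:2206.06517.

\bibitem{AF} K. Asada and D. Fujiwara, \emph{On some oscillatory integral transformations in $L^2(\mathbb R^n)$}, Japan. J. Math. 4 (1978), 299--361.

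\bibitem{B} V. Blomer, \emph{Subconvexity for twisted $L$-functions on $GL(3)$}, Amer. J. Math. 134 (2012), 1385--1421.

\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, \emph{Bounds for automorphic $L$-functions}, Invent. Math. 112 (1993), 1--8.

\bibitem{GHLN} S. Ganguly, P. Humphries, Y. Lin and R. Nunes, \emph{Strong hybrid subconvexity for twisted selfdual $GL_3$ $L$-functions}, arXiv:2408.00596.

\bibitem{G} D. Goldfeld, \emph{Automorphic forms and $L$-functions for the group $GL(n,\mathbb R)$}, Cambridge Univ. Press, 2006.

\bibitem{HN} R. Holowinsky and P. D. Nelson, \emph{Subconvex bounds on $GL_3$ via degeneration to frequency zero}, arXiv:1801.08593.

\bibitem{HuN} Y. Hu and P. D. Nelson, \emph{Subconvex bounds for $U_{n+1}\times U_n$ in horizontal aspects}, arXiv:2309.06314.

\bibitem{HX} B. Huang and Z. Xu, \emph{Hybrid subconvexity bounds for twists of $GL(3)\times GL(2)$ $L$-functions}, arXiv:2103.11361.

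\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{IS} H. Iwaniec and P. Sarnak, \emph{$L^\infty$ norms of eigenfunctions of arithmetic surfaces}, Ann. of Math. 141 (1995), 301--320.

\bibitem{K} N. M. Katz, \emph{Exponential sums and differential equations}, Ann. of Math. Stud. 124, Princeton Univ. Press, 1990.

\bibitem{Li} Y. Lin, \emph{Bounds for twists of $GL(3)$ $L$-functions}, arXiv:1802.05111.

\bibitem{LNQ} Y. Lin, R. Nunes and Z. Qi, \emph{Strong subconvexity for self-dual $GL(3)$ $L$-functions}, Int. Math. Res. Not. (2023).

\bibitem{LWY} J. Liu, Y. Wang and Y. Ye, \emph{A proof of Selberg's orthogonality for automorphic $L$-functions}, Manuscripta Math. 118 (2005), 135--149.

\bibitem{Ma} S. Marshall, \emph{Subconvexity for $L$-functions on $U(n)\times U(n+1)$ in the depth aspect}, arXiv:2309.16667.

\bibitem{Mu1} R. Munshi, \emph{The circle method and bounds for $L$-functions - IV: Subconvexity for twists of $GL(3)$ $L$-functions - B}, arXiv:1311.6120.

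\bibitem{Mu2} R. Munshi, \emph{Twists of $GL(3)$ $L$-functions}, arXiv:1604.08000.

\bibitem{N} P. D. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.

\bibitem{Oh} H. Oh, \emph{Uniform pointwise bounds for matrix coefficients of unitary representations and applications to Kazhdan constants}, Duke Math. J. 113 (2002), 133--192.

\bibitem{PS} I. Piatetski-Shapiro, \emph{Complex representations of $GL(2,K)$ for finite fields $K$}, Contemp. Math. 16, Amer. Math. Soc., 1983.

\bibitem{RS} Z. Rudnick and P. Sarnak, \emph{Zeros of principal $L$-functions and random matrix theory}, Duke Math. J. 81 (1996), 269--322.

\bibitem{Sc} R. Schumacher, \emph{Subconvexity for $GL_3(\mathbb A_F)$ $L$-functions}, arXiv:2612.44846.

\bibitem{Sh} P. Sharma, \emph{Subconvexity for $GL(3)\times GL(2)$ twists} (with an appendix by W. Sawin), arXiv:1906.09493.

\bibitem{V} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010), 989--1094.

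\bibitem{Y} L. Yang, \emph{Relative trace formula, subconvexity and quantitative nonvanishing of Rankin-Selberg $L$-functions for $GL(n+1)\times GL(n)$}, arXiv:2309.07534.

\end{thebibliography}

\end{document}
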